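\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FH}{\mathrm{FH}_{\lambda}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Countable fundamental groups without property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

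\begin{abstract}
Connes proved that the II$_1$ factor of an ICC Kazhdan group has countable fundamental group and countable outer automorphism group. We show that for torsion-free hyperbolic groups it is enough to assume that the first cohomology with tempered coefficients vanishes; the outer automorphism group is then countable modulo characters. The result covers sufficiently pinched negatively curved manifolds, negatively curved K\"ahler manifolds and lattices in thick Fuchsian buildings. It yields strongly solid factors with the Haagerup property and countable fundamental group. The proof rests on a local rigidity theorem in the trace norm, which for these groups holds precisely when the cohomology vanishes.
\end{abstract}

\maketitle

\section{Introduction}

The fundamental group $\F(M)$ of a II$_1$ factor $M$ consists of the numbers $t>0$ for which the amplification $M^t$ is isomorphic to $M$. We study $\F(M)$ and $\Out(M)$ when $M=L(\G)$ is the factor of a negatively curved group. Background can be found in the book \cite{AP} and in Popa's survey \cite{Popa-ICM}. We use the separability argument of Connes \cite{Connes80}, an estimate in the manner of Cowling, Haagerup and Howe \cite{CHH}, and the technique of rescaled limit cocycles, as in Shalom \cite{Shalom-inv}.

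\begin{definition}\label{def:main}
Let $\G$ be a group with a finite symmetric generating set $S$ and left regular representation $\lambda$. A unitary representation $\sigma$ of $\G$ is \emph{tempered} if $\|\sigma(f)\|\le\|\lambda(f)\|$ for all $f\in\C[\G]$.
\begin{itemize}
\item[(a)] $\G$ has \emph{property $\FH$} if it is nonamenable and $H^1(\G,\sigma)=0$ for every tempered $\sigma$. The vanishing means that each affine isometric action with linear part $\sigma$ has a fixed point.
\item[(b)] $\G$ has \emph{rapid decay} if there are $C,d>0$ such that $\|\lambda(f)\|\le C(1+r)^d\|f\|_2$ whenever $f$ is supported in the word ball $B_r$.
\item[(c)] $\G$ has \emph{amenable centralizers} if the centralizer of each $g\ne e$ is amenable.
\end{itemize}
\end{definition}

Torsion-free hyperbolic groups satisfy (b) by \cite{Jolissaint}, \cite{Harpe}, and they satisfy (c) because their centralizers are cyclic. For infinite groups, condition (a) lies between two familiar ones:
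\[
\text{property (T)}\quad\Longrightarrow\quad \FH\quad\Longrightarrow\quad b_1^{(2)}(\G)=0 .
\]
Unlike property (T), it is compatible with the Haagerup property. Vanishing theorems of this type for rank one lattices were studied by Shalom \cite{Shalom-ann}.

Connes \cite{Connes80} showed that $\F(L(\G))$ and $\Out(L(\G))$ are countable if $\G$ is an ICC group with property (T). His argument extends to factors with a suitable relatively rigid subalgebra \cite{NPS}. Popa's deformation/rigidity theory has produced many computations of $\F(M)$, using Cartan subalgebras, free product decompositions and other structure; see for instance \cite{Popa-Betti}, \cite{IPP}, \cite{OP}. Recently the factors of Kazhdan lattices were classified up to stable isomorphism \cite{OAI-lattices}, and property (T) factors with nontrivial fundamental group were constructed \cite{T-examples}. At the other extreme, the free group factors are all isomorphic and have fundamental group $\R_{>0}$ \cite{OAI-free}. The same holds for the factors of closed orientable hyperbolic surfaces, since they are free group factors \cite{Shl-Fuchsian}.

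This leaves the question of whether Connes' theorem holds for any hyperbolic group that has no infinite Kazhdan subgroup. Factors of ICC hyperbolic groups are strongly solid \cite{CS}, so they have no Cartan subalgebra. If the group has the Haagerup property, they have no diffuse relatively rigid subalgebra either \cite{Popa-Betti}. Free entropy distinguishes some of them from the free group factors \cite{Houdayer}, \cite{Shl-sofic}, but it gives no bound on the fundamental group. To our knowledge, no strongly solid factor with the Haagerup property was known to have countable fundamental group. We prove the following.

\begin{theorem}\label{thm:main}
Let $\G$ be a torsion-free hyperbolic group with property $\FH$. Then $\F(L(\G))$ is countable, and $\Hom(\G,\T)$ embeds in $\Out(L(\G))$ as an open subgroup of countable index.
\end{theorem}

Theorem~\ref{thm:main} is a special case of Theorem~\ref{thm:countable} in Section~\ref{sec:countable}. For concrete examples, consider the groups
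\[
\G_{m,q}=\langle a_i,\ i\in\Z/m \mid a_i^q=1,\ a_ia_{i+1}=a_{i+1}a_i\rangle ,\qquad m\ge5,\ q\ge 2 .
\]
They are cocompact lattices in Bourdon's Fuchsian buildings \cite{Bourdon}. In particular they are hyperbolic, and their commutator subgroups are torsion-free of finite index.

\begin{corollary}\label{cor:examples}
The conclusions of Theorem~\ref{thm:main} hold if $\G$ is
\begin{itemize}
\item[(i)] the fundamental group of a closed Riemannian manifold of dimension $n\ge4$ with sectional curvature $-1\le K\le -a^2$, where $a>2/(n-1)$;
\item[(ii)] the fundamental group of a closed K\"ahler manifold of complex dimension at least two with negative sectional curvature;
\item[(iii)] a torsion-free subgroup of finite index in $\G_{m,q}$, where $q\ge 4(m-3)^2$.
\end{itemize}
\end{corollary}

No arithmetic or locally symmetric structure is needed. Besides real and complex hyperbolic manifolds, (i) includes sufficiently pinched Gromov--Thurston manifolds \cite{GT}, and (ii) includes the Mostow--Siu surfaces \cite{MS}.

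The groups in (iii) act properly on CAT(0) cube complexes \cite{Davis}. They therefore have the Haagerup property \cite{CCJJV}, and so do their factors \cite{Choda}. The fundamental group of a fake projective plane \cite{Mumford} belongs to (ii). It has the Haagerup property, being a lattice in $PU(2,1)$, and it has finite abelianization. Together with \cite{CS} this gives:

\begin{corollary}
There are strongly solid II$_1$ factors with the Haagerup property whose fundamental group and outer automorphism group are both countable.
\end{corollary}

Countability of the fundamental group passes to many larger algebras, and twisting by scalar cocycles produces new factors. The second statement below is the counterpart of a result proved in \cite{NPS} under relative property (T).

\begin{theorem}\label{thm:over}
\
\begin{itemize}
\item[(i)] Let $G$ be a torsion-free hyperbolic group that contains a finitely generated subgroup with property $\FH$. Then $\F(L(G)*N)$ is countable for every tracial von Neumann algebra $N$ with separable predual, including $N=\C$.
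\item[(ii)] Let $\G$ be as in Theorem~\ref{thm:main}. The map that sends $[c]\in H^2(\G,\T)$ to the stable isomorphism class of the twisted factor $L(\G,c)$ has countable fibers. If $b_2(\G)>0$, these factors form continuum many stable isomorphism classes.
\end{itemize}
\end{theorem}

All of these results come from a rigidity property of homomorphisms. Let $(M,\tau)$ be a von Neumann algebra with a faithful normal tracial state and let $p\in M$ be a nonzero projection. A \emph{projective homomorphism} $\pi:\G\to U(pMp)$ is a map with $\pi(e)=p$ and $\pi(g)\pi(h)\in\T\,\pi(gh)$. Conjugation by $\pi$ is a unitary representation $\Ad\pi$ of $\G$ on $L^2(pMp)$ that fixes $p$.

\begin{definition}\label{def:rigid}
We call $\pi$ \emph{tempered} if the restriction of $\Ad\pi$ to $L^2(pMp)\ominus\C p$ is tempered. We call $\G$ \emph{locally rigid} if for every $\ep>0$ there is $\delta>0$ with the following property. Let $(M,\tau)$ be arbitrary, let $\tau(p),\tau(q)\ge1/2$, and let $\pi:\G\to U(pMp)$ and $\rho:\G\to U(qMq)$ be tempered projective homomorphisms with
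\[
\max_{s\in S}\|\pi(s)-\rho(s)\|_2<\delta .
\]
Then there is $w\in M$ such that
\[
w^*w=p,\qquad ww^*=q,\qquad \|w-p\|_2<\ep,\qquad \rho(g)\in\T\, w\pi(g)w^*\quad\text{for all } g\in\G .
\]
\end{definition}

\begin{theorem}\label{thm:iff}
A finitely generated nonamenable group with rapid decay and amenable centralizers is locally rigid if and only if it has property $\FH$.
\end{theorem}

As in Connes' proof, we look for an intertwiner by means of the action $x\mapsto\rho(g)x\pi(g)^*$. The difficulty is that closeness in $\|\cdot\|_2$ gives no control of this action on elements that concentrate on projections of small trace. We show that on such elements its coefficients are dominated by those of $\Ad\pi$ and $\Ad\rho$, which are nonnegative. Rapid decay turns this domination into temperedness, and then property $\FH$ applies. The method gives countability only; it does not compute $\F(L(\G))$.

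Section~\ref{sec:reps} contains two facts about unitary representations, and Section~\ref{sec:homs} contains the domination argument. Theorem~\ref{thm:iff} is proved in Section~\ref{sec:rigid}, and Theorems~\ref{thm:main} and \ref{thm:over} are proved in Section~\ref{sec:countable}. In Section~\ref{sec:examples} we verify property $\FH$ for the groups of Corollary~\ref{cor:examples}.

\section{Tempered representations}\label{sec:reps}

Throughout, $\G$ is nonamenable and $S$ is a finite symmetric generating set. We fix a free ultrafilter $\omega$ on $\mathbb N$. Limits over $n$ and ultraproducts are taken along $\omega$.

We use the following standard facts; see \cite[Appendices F and G]{BHV}. Temperedness is preserved by subrepresentations, direct sums, complex conjugation, restriction, induction, and tensoring with any unitary representation. It is preserved by ultraproducts, directly from the definition. A representation induced from an amenable subgroup is tempered. Since $\G$ is nonamenable, a tempered representation of $\G$ has no invariant line.

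The first lemma is a version of the argument in \cite{CHH}.

\begin{lemma}\label{lem:RD}
Suppose that $\G$ has rapid decay. Let $\sigma$ be a unitary representation such that
\[
\sum_{g}f(g)\,|\langle\sigma(g)\xi,\xi\rangle|\le\|\lambda(f)\|\,\|\xi\|^2
\]
for all vectors $\xi$ and all finitely supported $f\ge0$. Then $\sigma$ is tempered.
\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector and put $\varphi(g)=\langle\sigma(g)\xi,\xi\rangle$. For $f=|\varphi|1_{B_r}$ the hypothesis gives $\|f\|_2^2\le\|\lambda(f)\|\le C(1+r)^d\|f\|_2$. Hence $\|\varphi1_{B_r}\|_2\le C(1+r)^d$ for all $r$.

Let $h\in\C[\G]$ be supported in $B_r$. The element $a=(h^*h)^k$ is supported in $B_{2rk}$, and $\|a\|_2\le\|\lambda(a)\|=\|\lambda(h)\|^{2k}$. By the inequalities of Jensen and Cauchy--Schwarz,
\[
\|\sigma(h)\xi\|^{2k}\le\langle\sigma(a)\xi,\xi\rangle=\sum_g a(g)\varphi(g)\le C(1+2rk)^d\,\|\lambda(h)\|^{2k}.
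\]
Taking $2k$-th roots and letting $k\to\infty$ gives $\|\sigma(h)\xi\|\le\|\lambda(h)\|$.
\end{proof}

\begin{notation}\label{not:ultra}
Let $\sigma_n:\G\to U(H_n)$ be projective representations, so that $\sigma_n(e)=1$ and $\sigma_n(g)\sigma_n(h)=\mu_n(g,h)\sigma_n(gh)$ with $\mu_n(g,h)\in\T$. Suppose that $\xi_n\in H_n$ are unit vectors with
\[
\lim_n\|\sigma_n(g)\xi_n-\xi_n\|=0\quad\text{for all } g\in\G .
\]
Evaluating on $\xi_n$ shows that $\lim_n\mu_n(g,h)=1$. Thus the $\sigma_n$ define a unitary representation $\sigma$ on the ultraproduct $H=\prod_\omega H_n$, and $\sigma$ fixes $\xi=(\xi_n)$. We write $\sigma^0$ for the restriction of $\sigma$ to $H\ominus\C\xi$.
\end{notation}

\begin{proposition}\label{prop:line}
If $H^1(\G,\sigma^0)=0$, there are unit vectors $\zeta_n\in H_n$ with $\lim_n\|\zeta_n-\xi_n\|=0$ such that the line $\C\zeta_n$ is $\sigma_n$-invariant for $\omega$-almost all $n$.
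\end{proposition}

\begin{proof}
On the unit sphere of $H_n$ consider the continuous function
\[
D_n(\zeta)=\max_{s\in S}\operatorname{dist}(\sigma_n(s)\zeta,\C\zeta).
\]
Set $t_n=D_n(\xi_n)^{1/2}+1/n$, so that $\lim_nt_n=0$. Ekeland's variational principle \cite{Ekeland} provides a unit vector $\zeta_n$ with $D_n(\zeta_n)+t_n\|\zeta_n-\xi_n\|\le D_n(\xi_n)$ and
\begin{equation}\label{eq:ekeland}
D_n(\zeta)\ge D_n(\zeta_n)-t_n\|\zeta-\zeta_n\|\quad\text{for all unit vectors }\zeta\in H_n .
\end{equation}
In particular $\|\zeta_n-\xi_n\|\le t_n$, so $(\zeta_n)$ also represents $\xi$. Put $d_n=D_n(\zeta_n)$. It suffices to show that $d_n=0$ for $\omega$-almost all $n$. Suppose instead that $d_n>0$ for $\omega$-almost all $n$.

Let $P_n$ be the projection onto $\zeta_n^\perp$ and write
\[
\sigma_n(g)\zeta_n=a_n(g)\zeta_n+c_n(g),\qquad a_n(g)\in\C,\quad c_n(g)\perp\zeta_n .
\]
Then $|a_n(g)|\le1$ and $\lim_na_n(g)=1$. Applying $P_n$ to $\sigma_n(g)\sigma_n(h)\zeta_n$ gives
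\begin{equation}\label{eq:cocycle}
\mu_n(g,h)\,c_n(gh)=a_n(h)\,c_n(g)+P_n\sigma_n(g)c_n(h).
\end{equation}
By induction on the word length, $\|c_n(g)\|\le|g|\,d_n$. Hence $b(g)=(c_n(g)/d_n)_n$ is a well defined vector of $H\ominus\C\xi$. The ultraproduct of the $P_n$ is the projection onto this $\sigma$-invariant subspace, so \eqref{eq:cocycle} yields $b(gh)=b(g)+\sigma^0(g)b(h)$.

By hypothesis $b(g)=\eta-\sigma(g)\eta$ for some $\eta\perp\xi$. Represent $\eta$ by a bounded sequence with $\eta_n\perp\zeta_n$, and put $v_n=\zeta_n+d_n\eta_n$. For $s\in S$,
\[
\frac{\sigma_n(s)v_n-a_n(s)v_n}{d_n}=\Big(\frac{c_n(s)}{d_n}-\eta_n+\sigma_n(s)\eta_n\Big)+(1-a_n(s))\eta_n ,
\]
and the right side tends to zero. Since $\|v_n\|\ge1$, the unit vectors $\zeta_n'=v_n/\|v_n\|$ satisfy
\[
\lim_n D_n(\zeta_n')/d_n=0,\qquad \|\zeta_n'-\zeta_n\|\le2d_n\|\eta_n\| .
\]
But \eqref{eq:ekeland} gives $D_n(\zeta_n')/d_n\ge1-2t_n\|\eta_n\|$, which tends to $1$. This is a contradiction.
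\end{proof}

\section{Tempered homomorphisms}\label{sec:homs}

For $x\in M$ we write $\|x\|_1=\tau(|x|)$ and $\|x\|_2=\tau(x^*x)^{1/2}$. The canonical unitaries of a twisted group algebra or of a crossed product are denoted by $u_g$. If $\pi:\G\to U(pMp)$ is tempered, then the only $\Ad\pi$-invariant vectors in $L^2(pMp)$ are the multiples of $p$. In particular $pMp$ is a factor.

\begin{lemma}\label{lem:sources}
The map $\G\ni g\mapsto u_g$ is tempered in each of the following algebras.
\begin{itemize}
\item[(i)] $L(G,c)$, where $G\supset\G$ is a countable group, $c\in Z^2(G,\T)$ is normalized, and the centralizer $C_\G(k)$ is amenable for every $k\in G\setminus\{e\}$.
\item[(ii)] $L(G)*N$, where $G$ is as in {\rm(i)} and $N$ is any tracial von Neumann algebra.
\item[(iii)] $L^\infty(X)\rtimes\G$, where $\G$ has amenable centralizers and acts on the probability space $X$, preserving the measure, with tempered Koopman representation on $L^2(X)\ominus\C$.
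\end{itemize}
\end{lemma}

\begin{proof}
(i) Conjugation by $\G$ permutes the lines $\C u_k$, $k\neq e$. It is therefore a direct sum of representations induced from characters of the groups $C_\G(k)$.

(ii) The $L(G)$-bimodule $L^2(L(G)*N)\ominus\ell^2(G)$ is a multiple of the coarse bimodule $\ell^2(G)\otimes\ell^2(G)$. Conjugation by $\G$ permutes the standard basis of the latter freely, so it acts as a multiple of $\lambda$.

(iii) Conjugation on $L^2(X)\otimes\ell^2(\G)$ is the tensor product of the Koopman representation with the conjugation representation on $\ell^2(\G)$. Each of the two is the sum of a trivial line and a tempered representation.
\end{proof}

The next inequality is a standard form of the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:CS}
For $a,b,x\in M$,
\[
|\tau(axb^*x^*)|^2\le\tau\big(a|x^*|a^*|x^*|\big)\,\tau\big(b|x|b^*|x|\big).
\]
\end{lemma}

\begin{proof}
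Let $x=v|x|$ be the polar decomposition, so that $x=|x^*|^{1/2}v|x|^{1/2}$. Put $A=|x^*|^{1/2}a|x^*|^{1/2}$ and $B=|x|^{1/2}b|x|^{1/2}$. By the trace property, $\tau(axb^*x^*)=\tau(AvB^*v^*)$, and this has modulus at most $\|A\|_2\|B\|_2$. Finally $\|A\|_2^2=\tau(a|x^*|a^*|x^*|)$ and $\|B\|_2^2=\tau(b|x|b^*|x|)$.
\end{proof}

The following estimate makes no assumption on the distance between $\pi$ and $\rho$.

\begin{lemma}\label{lem:dominate}
Let $\pi:\G\to U(pMp)$ and $\rho:\G\to U(qMq)$ be tempered projective homomorphisms with $\tau(p),\tau(q)\ge1/2$. For $x\in qMp$ and finitely supported $f\ge0$,
\[
\sum_gf(g)\,\big|\tau\big(\rho(g)x\pi(g)^*x^*\big)\big|\le2\|f\|_1\|x\|_1^2+\|\lambda(f)\|\,\|x\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $|x|=\tau(p)^{-1}\|x\|_1\,p+y$ with $y\in L^2(pMp)\ominus\C p$. Then
\begin{align*}
\sum_gf(g)\,\tau\big(\pi(g)|x|\pi(g)^*|x|\big)&=\frac{\|f\|_1\|x\|_1^2}{\tau(p)}+\langle(\Ad\pi)(f)y,y\rangle\\
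&\le2\|f\|_1\|x\|_1^2+\|\lambda(f)\|\,\|x\|_2^2 .
\end{align*}
The same bound holds for $\rho$ and $|x^*|\in qMq$. By Lemma~\ref{lem:CS}, $|\tau(\rho(g)x\pi(g)^*x^*)|$ is at most the average of the nonnegative numbers $\tau(\pi(g)|x|\pi(g)^*|x|)$ and $\tau(\rho(g)|x^*|\rho(g)^*|x^*|)$. Multiply by $f(g)$ and sum.
\end{proof}

\begin{notation}\label{not:seq}
Let $\pi_n:\G\to U(p_nM_np_n)$ and $\rho_n:\G\to U(q_nM_nq_n)$ be tempered projective homomorphisms with $\tau_n(p_n),\tau_n(q_n)\ge1/2$ and
\[
\lim_n\|\pi_n(g)-\rho_n(g)\|_2=0\quad\text{for all } g\in\G .
\]
The case $g=e$ gives $\lim_n\|p_n-q_n\|_2=0$, and hence $\lim_n\|q_np_n-p_n\|_2=0$. Discarding a set of indices not in $\omega$, we may assume that $q_np_n\ne0$. Define
\[
H_n=q_nL^2(M_n)p_n,\qquad\sigma_n(g)x=\rho_n(g)x\pi_n(g)^*,\qquad\xi_n=\frac{q_np_n}{\|q_np_n\|_2}.
\]
We have $\sigma_n(g)(q_np_n)=\rho_n(g)\pi_n(g)^*$, and this is within $\|\rho_n(g)-\pi_n(g)\|_2$ of $p_n$. So we are in the setting of Notation~\ref{not:ultra}.
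\end{notation}

We now split $H$ into a uniformly integrable part and a concentrated part. This dichotomy goes back to Connes' work on property Gamma \cite[Section~2]{Connes76}.

\begin{proposition}\label{prop:tempered}
If $\G$ has rapid decay, then the representation $\sigma^0$ arising from Notation~\ref{not:seq} is tempered.
\end{proposition}

\begin{proof}
Let $H_b\subset H$ be the closure of the set of vectors represented by sequences $x_n\in q_nM_np_n$ that are bounded in operator norm. This subspace is $\sigma$-invariant and contains $\xi$. Thus $\sigma^0$ is the direct sum of its restrictions to $H_b\ominus\C\xi$ and to $H_b^\perp$.

Consider $H_b$ first. For a bounded sequence $(x_n)$ as above,
\begin{align*}
\|x_n-p_nx_n\|_2&\le\|q_n-p_n\|_2\,\|x_n\|,\\
\|p_n\,\sigma_n(g)x_n-\Ad\pi_n(g)(p_nx_n)\|_2&\le\|\rho_n(g)-\pi_n(g)\|_2\,\|x_n\| .
\end{align*}
Hence $(x_n)\mapsto(p_nx_n)$ extends to an isometry $H_b\to\prod_\omega L^2(p_nM_np_n)$ that intertwines $\sigma$ with the ultraproduct of the $\Ad\pi_n$. It sends $\xi$ to the class of $(p_n/\|p_n\|_2)$. It therefore embeds $H_b\ominus\C\xi$ into $\prod_\omega\big(L^2(p_nM_np_n)\ominus\C p_n\big)$, which carries a tempered representation.

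Now let $\eta\in H_b^\perp$. By density we can represent $\eta$ by elements $x_n\in q_nM_np_n$ with $\sup_n\|x_n\|_2<\infty$. Let $x_n=v_n|x_n|$ be the polar decomposition. The partial isometries $v_n$ lie in $q_nM_np_n$, so they represent a vector of $H_b$. Consequently
\[
\lim_n\|x_n\|_1=\lim_n\tau_n(v_n^*x_n)=\langle\eta,(v_n)\rangle=0 .
\]
Passing to the limit in Lemma~\ref{lem:dominate}, we obtain
\[
\sum_gf(g)\,|\langle\sigma(g)\eta,\eta\rangle|\le\|\lambda(f)\|\,\|\eta\|^2
\]
for all finitely supported $f\ge0$. By Lemma~\ref{lem:RD}, the restriction of $\sigma$ to $H_b^\perp$ is tempered.
\end{proof}

\section{Locally rigid groups}\label{sec:rigid}

Theorem~\ref{thm:iff} is the combination of the two results of this section. The first does not require amenable centralizers, and the second does not require rapid decay.

\begin{theorem}\label{thm:rigid}
A finitely generated group with rapid decay and property $\FH$ is locally rigid.
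\end{theorem}

\begin{proof}
Suppose that the condition of Definition~\ref{def:rigid} fails for some $\ep>0$. Choose counterexamples $\pi_n,\rho_n$ for $\delta=1/n$. For $s\in S$ we have $p_n=\pi_n(s)\pi_n(s)^*$ and $q_n=\rho_n(s)\rho_n(s)^*$, so $\|p_n-q_n\|_2\le2/n$.

For each $g\ne e$ fix a word $g=s_1\cdots s_k$ in $S$. Replace $\pi_n(g)$ by $\pi_n(s_1)\cdots\pi_n(s_k)$, and do the same for $\rho_n$. This multiplies the values by scalars, which affects neither temperedness nor the required conclusion. Now $\|\pi_n(g)-\rho_n(g)\|_2\le k/n$, and we are in the setting of Notation~\ref{not:seq}.

By Proposition~\ref{prop:tempered} and property $\FH$, we have $H^1(\G,\sigma^0)=0$. Proposition~\ref{prop:line} then gives unit vectors $\zeta_n\in q_nL^2(M_n)p_n$ with $\lim_n\|\zeta_n-\xi_n\|_2=0$ such that, for $\omega$-almost all $n$,
\begin{equation}\label{eq:intertwine}
\rho_n(g)\,\zeta_n\,\pi_n(g)^*=\chi_n(g)\,\zeta_n\quad\text{for all } g\in\G,
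\end{equation}
with $\chi_n(g)\in\T$. By uniqueness of the polar decomposition, $|\zeta_n|\in L^2(p_nM_np_n)$ is $\Ad\pi_n$-invariant and $|\zeta_n^*|\in L^2(q_nM_nq_n)$ is $\Ad\rho_n$-invariant. As $\pi_n$ and $\rho_n$ are tempered, these vectors are multiples of $p_n$ and $q_n$ respectively. It follows that $w_n=\tau_n(p_n)^{1/2}\zeta_n$ is a partial isometry in $M_n$ with $w_n^*w_n=p_n$ and $w_nw_n^*=q_n$.

Equation \eqref{eq:intertwine} now reads $\rho_n(g)=\chi_n(g)\,w_n\pi_n(g)w_n^*$. Moreover $\lim_n\|w_n-p_n\|_2=0$, because $\lim_n\|\tau_n(p_n)^{1/2}\xi_n-p_n\|_2=0$. This contradicts the choice of $\pi_n$ and $\rho_n$.
\end{proof}

For the converse we use the Gaussian deformation attached to a cocycle; see Peterson and Sinclair \cite{PS}.

\begin{proposition}
A locally rigid nonamenable group with amenable centralizers has property $\FH$.
\end{proposition}

\begin{proof}
Let $b$ be a cocycle for a tempered representation $\sigma$ on $K$. Replacing $K$ by the closed span of $b(\G)$, we may assume that $K$ is separable. Regard $K$ as a real Hilbert space and form the Gaussian action $\alpha$ of $\G$ on a probability space $X$. There are unitaries $W(\eta)\in L^\infty(X)$, $\eta\in K$, with
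\[
W(\eta+\eta')=W(\eta)W(\eta'),\qquad\alpha_g(W(\eta))=W(\sigma(g)\eta),\qquad\int W(\eta)=e^{-\|\eta\|^2/2}.
\]
The Koopman representation on $L^2(X)\ominus\C$ is the sum of the positive symmetric powers of $\sigma\oplus\bar\sigma$, so it is tempered. By Lemma~\ref{lem:sources}(iii), $\pi(g)=u_g$ is tempered in $M=L^\infty(X)\rtimes\G$.

For $t>0$, the formula $\theta_t(au_g)=aW(tb(g))u_g$ defines a trace preserving automorphism of $M$. Hence $\rho_t=\theta_t\circ\pi$ is tempered, and $\|\rho_t(s)-\pi(s)\|_2\to0$ as $t\to0$. By local rigidity, for some $t>0$ there is a unitary $w$ with $\|w-1\|_2<1/4$ and $\rho_t(g)\in\T\,wu_gw^*$ for all $g$. Since $\|wu_gw^*-u_g\|_2<1/2$,
\[
e^{-t^2\|b(g)\|^2/2}=|\tau(\rho_t(g)u_g^*)|=|\tau(wu_gw^*u_g^*)|>1/2\quad\text{for all } g\in\G .
\]
Thus $b$ is bounded, and a bounded cocycle is a coboundary.
\end{proof}

\section{Countability of symmetry groups}\label{sec:countable}

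Let $N$ be a II$_1$ factor with separable predual. For $j\in\Z$ let $N_j=N^{2^j}$, with normalized trace $\tau_j$. For $t\in(2^{j-1},2^j]$ fix a projection $p_t\in N_j$ with $\tau_j(p_t)=2^{-j}t$, and identify $N^t$ with $p_tN_jp_t$.

Consider the pairs $(t,\pi)$ in which $t>0$ and $\pi:\G\to U(N^t)$ is a tempered projective homomorphism. We say that $(t,\pi)$ and $(t',\pi')$ are \emph{equivalent} if $t=t'$ and there is $w\in U(N^t)$ with $\pi'(g)\in\T\,w\pi(g)w^*$ for all $g$. The next step is the separability argument of \cite{Connes80}.

\begin{proposition}\label{prop:count}
If $\G$ is locally rigid, there are only countably many equivalence classes of pairs $(t,\pi)$.
\end{proposition}

\begin{proof}
Take $\delta$ from Definition~\ref{def:rigid} for $\ep=1$, and fix $j$. Suppose that $t,t'\in(2^{j-1},2^j]$ and that $\|\pi(s)-\pi'(s)\|_2<\delta$ in $N_j$ for all $s\in S$. Local rigidity gives a partial isometry $w$ from $p_t$ to $p_{t'}$ with $\pi'(g)\in\T\,w\pi(g)w^*$. Then $p_t$ and $p_{t'}$ have the same trace. So $t=t'$, and the pairs are equivalent.

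Hence inequivalent pairs with the same $j$ give $\delta$-separated points $(\pi(s))_{s\in S}$ in the separable space $L^2(N_j)^S$. There are only countably many such points for each $j$.
\end{proof}

We give $\Aut(M)$ the topology of pointwise convergence in $\|\cdot\|_2$, and $\Out(M)$ the quotient topology. A character $\chi\in\Hom(\G,\T)$ acts on $L(\G,c)$ by $\theta_\chi(u_g)=\chi(g)u_g$.

\begin{theorem}\label{thm:countable}
Let $\G$ be a finitely generated group with rapid decay and property $\FH$.
\begin{itemize}
\item[(i)] If a II$_1$ factor $N$ with separable predual admits a tempered projective homomorphism $\G\to U(N)$, then $\F(N)$ is countable.
\end{itemize}
Suppose in addition that $\G$ has amenable centralizers.
\begin{itemize}
\item[(ii)] For every normalized $c\in Z^2(\G,\T)$, the algebra $M=L(\G,c)$ is a II$_1$ factor with countable fundamental group. The map $\chi\mapsto\theta_\chi$ embeds $\Hom(\G,\T)$ in $\Out(M)$ as an open subgroup of countable index.
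\item[(iii)] For every II$_1$ factor $N$ with separable predual, there are only countably many pairs $([c],t)\in H^2(\G,\T)\times\R_{>0}$ with $L(\G,c)\cong N^t$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:rigid}, $\G$ is locally rigid. Isomorphisms of II$_1$ factors preserve the normalized trace, so they carry tempered projective homomorphisms to tempered ones.

(i) For each $t\in\F(N)$, an isomorphism $N\to N^t$ produces a pair $(t,\pi)$. Apply Proposition~\ref{prop:count}.

(ii) By Lemma~\ref{lem:sources}(i), the map $g\mapsto u_g$ is tempered. So $M$ is a II$_1$ factor, and $\F(M)$ is countable by (i).

Take $\delta$ for $\ep=1$, and let $\theta\in\Aut(M)$ satisfy $\|\theta(u_s)-u_s\|_2<\delta$ for all $s\in S$. Local rigidity gives $w\in U(M)$ and $\chi:\G\to\T$ with $\theta(u_g)=\chi(g)\,wu_gw^*$. The maps $g\mapsto\theta(u_g)$ and $g\mapsto wu_gw^*$ have the same multiplier $c$. Hence $\chi$ is a character and $\theta=\Ad w\circ\theta_\chi$. The subgroup $\Inn(M)\cdot\{\theta_\chi\}$ thus contains a neighborhood of the identity. It is open, and its index is countable because $\Aut(M)$ is separable.

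It remains to check injectivity. If $\theta_\chi=\Ad w$, then $u_g^*wu_g=\chi(g)w$ for all $g$. Projecting onto $L^2(M)\ominus\C$ shows that $w-\tau(w)1$ either vanishes or spans an invariant line in a tempered representation. The second case is impossible, so $w$ is a scalar and $\chi=1$.

(iii) An isomorphism $L(\G,c)\to N^t$ produces a pair $(t,\pi)$ in which $\pi$ has multiplier $c$. Equivalent pairs have the same $t$ and cohomologous multipliers. Apply Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:over}]
Theorem~\ref{thm:main} is Theorem~\ref{thm:countable}(ii) with $c=1$.

For Theorem~\ref{thm:over}(i), let $\G\subset G$ be the given subgroup. Each ball $B_r$ of $\G$ lies in a ball of $G$ of radius at most a constant times $r$, so $\G$ inherits rapid decay from $G$. The centralizers $C_\G(k)$, $k\in G\setminus\{e\}$, are cyclic. By Lemma~\ref{lem:sources}(ii), $g\mapsto u_g$ is tempered in $L(G)*N$. This algebra is therefore a II$_1$ factor, and Theorem~\ref{thm:countable}(i) applies.

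The first assertion of Theorem~\ref{thm:over}(ii) follows from Theorem~\ref{thm:countable}(iii). If $b_2(\G)>0$, then $H^2(\G,\T)\cong\Hom(H_2(\G,\Z),\T)$ has the cardinality of the continuum, and the second assertion follows.
\end{proof}

\section{Groups with property \texorpdfstring{$\FH$}{FH}}\label{sec:examples}

Corollary~\ref{cor:examples} follows from Theorem~\ref{thm:main} and the two propositions below. The first uses two known estimates for the Hodge Laplacian on $L^2$ forms.

\begin{theorem}\label{thm:gap}
Let $X$ be a closed Riemannian manifold. The Laplacian on square integrable $1$-forms of the universal cover $\widetilde X$ has spectrum bounded away from zero in each of the following cases.
\begin{itemize}
\item[(i)] {\rm(Donnelly--Xavier \cite{DX})} $\dim X=n\ge4$ and $-1\le K\le-a^2$ with $a>2/(n-1)$.
\item[(ii)] {\rm(Gromov \cite{Gromov})} $X$ is K\"ahler, of complex dimension at least two, and $K<0$.
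\end{itemize}
\end{theorem}

\begin{proposition}
For $X$ as in Theorem~\ref{thm:gap}, the group $\G=\pi_1(X)$ is torsion-free and hyperbolic, and it has property $\FH$.
\end{proposition}

\begin{proof}
Since $X$ is closed and negatively curved, $\G$ is torsion-free, hyperbolic and nonamenable. Triangulate $X$. The combinatorial Laplacian in degree one on $\widetilde X$ is given by a square matrix $\Delta$ over $\C[\G]$. Zero lies in the spectrum of $\lambda(\Delta)$ if and only if it lies in the spectrum of the Hodge Laplacian on $1$-forms \cite[Theorems 1.59 and 2.68]{Luck}. So $\Delta$ is invertible as a matrix over $C^*_r(\G)$.

A tempered representation $\sigma$ extends to $C^*_r(\G)$, so $\sigma(\Delta)$ is invertible. This operator is the Laplacian $dd^*+d^*d$ on $1$-cochains of $X$ with coefficients in $\sigma$. Let $z$ be a cocycle and write $z=dd^*y+d^*dy$. Then $d^*dy=z-dd^*y$ is both a cocycle and orthogonal to all cocycles, so it vanishes. Thus $z$ is a coboundary, and $H^1(\G,\sigma)=H^1(X,\sigma)=0$.
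\end{proof}

For the groups $\G_{m,q}$ we argue with angles between subspaces of fixed vectors, in the spirit of Dymara and Januszkiewicz \cite{DJ}.

\begin{proposition}
If $m\ge5$ and $q\ge4(m-3)^2$, then every subgroup of finite index in $\G_{m,q}$ has property $\FH$.
\end{proposition}

\begin{proof}
The group $\G=\G_{m,q}$ is nonamenable, since it contains $\Z/q*\Z/q$. By Shapiro's lemma, and because induction preserves temperedness, it suffices to treat $\G$ itself. Consider an affine isometric action of $\G$ on a Hilbert space $H$ with tempered linear part $\sigma$. Let $P_i$ be the projection onto the vectors fixed by $\sigma(a_i)$. The projections $P_i$ and $P_{i+1}$ commute.

If $j\notin\{i-1,i,i+1\}$, then $a_i$ and $a_j$ generate $\Z/q*\Z/q$. The Bass--Serre tree of this group is $q$-regular, and its edges are indexed by the group elements. In the regular representation, the product of the two averaging projections therefore has the same norm as the simple random walk operator of the tree. That norm is $2\sqrt{q-1}/q$ by \cite{Kesten}. Since $\sigma$ is tempered,
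\[
\|P_iP_j\|\le\kappa:=\frac{2\sqrt{q-1}}{q},\qquad\text{and}\qquad(m-3)\kappa<1 .
\]

Choose a point $x_i\in H$ fixed by the finite group $\langle a_i,a_{i+1}\rangle$, and put $v_i=x_i-x_{i-1}$. Then $v_i\in P_iH$ and $\sum_iv_i=0$. We are free to replace each $x_i$ by $x_i-w_i$ with $w_i\in P_iP_{i+1}H$. This replaces $v_i$ by $v_i-w_i+w_{i-1}$. We choose the $w_i$ to solve
\[
w_i=P_{i+1}v_i+P_{i+1}w_{i-1},\qquad i\in\Z/m .
\]
The right side lies in $P_iP_{i+1}H$, and $\|P_{i+1}w_{i-1}\|=\|P_{i+1}P_{i-1}w_{i-1}\|\le\kappa\|w_{i-1}\|$. So a solution exists by the contraction principle.

After this replacement $P_{i+1}v_i=0$, and hence $v_i\perp v_{i+1}$ for all $i$. For $j\notin\{i-1,i,i+1\}$ we have $|\langle v_i,v_j\rangle|\le\frac{\kappa}{2}(\|v_i\|^2+\|v_j\|^2)$. Therefore
\[
0=\Big\|\sum_iv_i\Big\|^2\ge\big(1-(m-3)\kappa\big)\sum_i\|v_i\|^2 .
\]
All $v_i$ vanish, so the points $x_i$ coincide. Their common value is fixed by every generator of $\G$.
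\end{proof}

\end{document}
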